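\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{An Inverse Problem for Coupled Connection Laplacians with Several Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

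\begin{document}

\begin{abstract}
Consider $N$ connection Laplacians on a closed manifold of dimension $n\geq2$, each built from its own Riemannian metric, and couple them through lower order terms. Under pointwise nondegeneracy conditions, we show that the source-to-solution map on any open set, for a fractional power of this system or for its wave equation, determines the manifold, all the metrics, the bundles, the connections and the coupling. Nothing is assumed about geodesics, and the light cones may cross. The same method shows that local measurements determine a uniaxial birefringent medium in Maxwell's equations. The proof replaces the boundary control method, which requires a single light cone.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Calder\'on's problem asks whether the coefficients of an elliptic equation such as $\Delta_gu=0$ can be found from the Cauchy data of its solutions. A nonlocal counterpart was introduced in \cite{GSU} and put in geometric form in \cite{FGKU}. There the source-to-solution map of
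\[
\Delta_g^su=f
\]
on an arbitrary open subset of a closed manifold is shown to determine the manifold and its metric. This was extended to Dirac operators in \cite{QU}, and to connection Laplacians $\nabla^*\nabla+A$ in \cite{Chien}, which is our starting point. Exterior data and added potentials have since been treated in \cite{FGKRSU,FKU}. Uniqueness for the smooth local problem was recently obtained in \cite{OAIa,OAIb}.

The method of \cite{FGKU,QU,Chien} converts fractional data for an operator $P$ into data for
\begin{equation}\label{eq_wave}
(\partial_t^2+P)w=f.
\end{equation}
The wave problem is then solved by the boundary control method \cite{Bel87,BK}, which rests on Tataru's unique continuation theorem \cite{Tat} and was adapted to bundles in \cite{KOP}. This requires $P$ to have a single light cone. Only then is the region that waves can reach in a given time also the region in which they are known to be controllable. With several cones, the first region grows at the fastest speed and the second at the slowest.

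This gap is a long-standing obstacle; see \cite{Bel07} and the introduction of \cite{SUV}. Unique continuation holds for many systems with several speeds \cite{EINT}, and so does continuation of the data in time \cite{BL}. Recovery of the speeds from propagation of singularities, however, needs simplicity or a convex foliation \cite{Rac,SUV}; see also \cite{Yi} for recent work on multi-velocity systems. Elliptic methods have lately removed such assumptions for isotropic elasticity in $\RR^3$ \cite{OAIc,DDDZ}, where both metrics are conformal to a known one. For Maxwell's equations, the result of \cite{KLS} covers anisotropic media in which the speed does not depend on the polarization.

In this paper we treat systems with several unknown metrics that need not be conformal to each other, without any condition on their geodesics.

\subsection{Coupled connection Laplacians and source-to-solution maps}
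All objects are smooth. Let $M$ be a closed, connected manifold with Riemannian metrics $g_1,\dots,g_N$. For covectors we write $\langle\xi,\eta\rangle_k$ for the $g_k$-inner product and $q_k(\xi)=\langle\xi,\xi\rangle_k$. Let $E^1,\dots,E^N$ be Hermitian bundles of positive rank with compatible connections $\nabla^k$, and let $\Delta^{E^k}=(\nabla^k)^*\nabla^k$ be formed with $g_k$. Put $E=\bigoplus E^k$ and $L^2(M;E)=\bigoplus L^2(M,dV_{g_k};E^k)$.

\begin{definition}
Fix $m\in\{0,1\}$. A \emph{coupled connection Laplacian} is an operator
\begin{equation}\label{def_P}
P=\diag(\Delta^{E^1},\dots,\Delta^{E^N})+A,
\end{equation}
where $A=(A_{kl})$ is formally self-adjoint, $A_{kk}$ has order zero, and $A_{kl}$ has order at most $m$ for $k\neq l$.
\end{definition}

For $N=1$ these are the operators of \cite{Chien}. For $m=1$ they are all the formally self-adjoint operators with principal symbol $\diag(q_1,\dots,q_N)$. We assume throughout that $P\geq0$, and define $P^{-s}$ on $\operatorname{Ker}(P)^\perp$ by the spectral theorem, for $0<s<1$.

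\begin{definition}
Let $U\subset M$ be open. The \emph{fractional source-to-solution map} is $\cL^{\rm frac}f=P^{-s}f|_U$, for $f\in C_0^\infty(U;E)\cap\operatorname{Ker}(P)^\perp$. The \emph{wave source-to-solution map} $\cL^{\rm wave}_{2T}$ sends $f\in C_0^\infty((0,2T)\times U;E)$ to $w|_{(0,2T)\times U}$, where $w$ solves \eqref{eq_wave} with zero initial data.
\end{definition}

A \emph{structure-preserving isomorphism} between two such systems is a bundle isomorphism that covers a diffeomorphism and carries each $g_k$, each Hermitian bundle $E^k$, each $\nabla^k$ and $A$ to its counterpart. It preserves both maps.

If $A$ is block diagonal, each block can be moved by its own diffeomorphism without changing the data. The first condition below excludes this.

\begin{definition}
We call $P$ \emph{interacting} at $y\in M$ if the following graph on $\{1,\dots,N\}$ is connected: $k\neq l$ are joined when the order $m$ symbol of $A_{kl}$ does not vanish to infinite order at $y$. We call $P$ \emph{separated} at $y$ if one of the following holds.
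\begin{enumerate}
\item[(S1)] For all $k\neq l$, the form $g_k-g_l$ is definite on some $N$-dimensional subspace of $T_yM$.
\item[(S2)] On the unit sphere of some inner product on $T_y^*M$, the functions $q_1,\dots,q_N$ have pairwise disjoint ranges.
\end{enumerate}
\end{definition}

Two metrics are separated as soon as one exceeds the other on some $2$-plane, so their light cones may cross. Ordered metrics $g_1>\dots>g_N$ are separated if $N\leq\max(n,3)$; for $N=3$, use $g_2$ in (S2). Condition (S2) also allows any number of metrics that are close to distinct multiples of one metric.

\subsection{Main results and outline}
Consider two systems $P_i$ on $E_i\to M_i$, $i=1,2$, with the same $N$ and $m$. We say that they \emph{agree on $U$} if a structure-preserving isomorphism is given between their restrictions to two nonempty open sets. We use it to identify both sets with $U$. Let $d_i$ be the distance of a fixed metric on $M_i$ that dominates all $N$ metrics of $P_i$.

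\begin{thm}\label{thm_main}
Let $P_1,P_2\geq0$ be coupled connection Laplacians on closed, connected manifolds of dimension $n\geq2$ that agree on $U$. Suppose that $P_1$ is interacting and separated on a dense, connected, open subset of $M_1$. Assume that either
\begin{enumerate}
\item[(a)] the maps $\cL^{\rm frac}$ of $P_1$ and $P_2$ coincide for some $0<s<1$, or
\item[(b)] the maps $\cL^{\rm wave}_{2T}$ of $P_1$ and $P_2$ coincide for some $T>\max_i\max_{x\in M_i}d_i(x,U)$.
\end{enumerate}
Then there is a structure-preserving isomorphism $E_1\to E_2$ that is the identity over $U$.
\end{thm}

No nondegeneracy is required of $P_2$. If $n\geq2N$, then (S1) can fail only where some $g_k-g_l$ has corank at least two. This is a condition of codimension three, so in these dimensions the hypothesis on $P_1$ is generic. Some separation of the metrics is needed, as the following example, modeled on the spin echo, shows.

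\begin{ex}
Let $a$ be an odd function on $S^1=\RR/2\pi\mathbb Z$ with $|a|<1$. Put $R=\diag(1+a,1-a)$ and
\[
D=R^{-1}\Big(-i\partial_\vartheta+\sin\vartheta\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big),
\]
which is self-adjoint on $L^2(R\,d\vartheta)$. If $Du=zu$ on $[-1,1]$, then $v=e^{-iz\vartheta}u$ solves $v'=B(\vartheta)v$ with $B$ odd. Hence $v$ is even and $u(1)=e^{2iz}u(-1)$. So the resolvent of $D$, restricted to $I=S^1\setminus[-1,1]$, depends only on $a|_I$. For a closed manifold $(Y,g_Y)$, the same is then true of the data of $P=D^2+\Delta_Y$ on $I\times Y$. This operator has $m=1$, is interacting everywhere, and has metrics $(1\pm a)^2d\vartheta^2+g_Y$. The maximum of the ratio $(1+a)/(1-a)$ of their volume densities is an invariant, and it is not determined by $a|_I$.
\end{ex}

We leave open the remaining nonseparated cases, such as four arbitrary ordered metrics in dimension three, as well as couplings that vanish on open sets.

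Our second result concerns birefringence. An electromagnetic medium on an oriented $3$-manifold is a pair of metrics $(g_\epsilon,g_\mu)$, whose Hodge stars are the permittivity and the permeability. Maxwell's equations for $1$-forms $\mathsf E,\mathsf H$ and a current $2$-form $\mathsf J$ read
\[
\partial_t{*_\epsilon}\mathsf E=d\mathsf H-\mathsf J,\qquad \partial_t{*_\mu}\mathsf H=-d\mathsf E .
\]
The media of \cite{KLS} are those with $g_\mu$ conformal to $g_\epsilon$. A medium is \emph{uniaxial} if $g_\mu$ has exactly two distinct eigenvalues relative to $g_\epsilon$ at every point, as in a nematic liquid crystal. Let $\cL^{\rm Max}$ send $\mathsf J\in C_0^\infty((0,\infty)\times U;\Lambda^2)$ to $\mathsf E|_{(0,\infty)\times U}$, for zero initial data.

\begin{thm}\label{thm_max}
Let $M$ be a closed, connected, oriented $3$-manifold with $H^1(M;\RR)=0$, and let $U\subset M$ be nonempty, open and connected. If two uniaxial media agree on $U$ and have the same map $\cL^{\rm Max}$, then one is the pullback of the other by a diffeomorphism that is the identity on $U$.
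\end{thm}

The paper is organized as follows. Section 2 reduces fractional data to wave data by the argument of \cite{FGKU}. In Section 3 we construct a unitary operator $\cU$ with $\cU P_1=P_2\cU$, and prove a theorem of Holmgren type for the support of its kernel. Section 4 shows that the set over which $\cU$ is a bundle map has no boundary. Near a boundary point, let $\delta$ be the distance over which $\cU$ spreads supports, and let $\mu$ be the difference between the metrics of the two systems. The Holmgren theorem gives $\delta\lesssim\mu$, while the boundedness of $\cU$ gives $\mu\lesssim\delta^{1+\theta}$ with $\theta>0$. Together these force $\delta=0$. A local continuation argument with shrinking spheres appears, at fixed frequency, in \cite{CJLT}. Section 5 proves Theorem \ref{thm_max}, and is the only place where \cite{OAIa} is used.

\section{Transformation into a wave inverse problem}

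Write $\cC_i(t)=\cos(t\sqrt{P_i})$. Either kind of data determines these operators on $U$.

\begin{prop}\label{prop_cos}
Let $P_1,P_2$ agree on $U$. Then
\begin{equation}\label{eq_cos}
(\cC_1(t)f,h)=(\cC_2(t)f,h),\qquad f,h\in C_0^\infty(U;E),
\end{equation}
for all $t$ under assumption (a), and for $|t|<2T$ under assumption (b).
\end{prop}

\begin{proof}
In case (b), take sources $\chi(t)f$ with $\chi$ tending to the Dirac mass at $0$, and differentiate in $t$.

In case (a), put $H(t)=((e^{-tP_1}-e^{-tP_2})Pf,h)$, where $P$ is the common operator on $U$. Up to sign, $H^{(j)}$ is the same expression with $P^{j+1}f$ in place of $Pf$. This section is orthogonal to both kernels, so $H^{(j)}$ decays exponentially as $t\to\infty$. By finite speed of propagation (Lemma \ref{lem_cones}(a) below), $(\cC_1(\sigma)-\cC_2(\sigma))P^{j+1}f$ vanishes on $\supp h$ for small $\sigma$. The formula
\[
e^{-tP_i}=(4\pi t)^{-1/2}\int_\RR e^{-\sigma^2/4t}\,\cC_i(\sigma)\,d\sigma
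\]
then gives $H^{(j)}(t)=O(e^{-c/t})$ as $t\to0$.

On $\operatorname{Ker}(P_i)^\perp$ we have $\Gamma(s)P_i^{-s}=\int_0^\infty t^{s-1}e^{-tP_i}dt$. Thus (a) yields $\int_0^\infty t^{s-1}H^{(j)}(t)\,dt=0$. Integrating by parts $j$ times and substituting $t=1/\sigma$, we find
\[
\int_0^\infty\sigma^j\,\sigma^{-s-1}H(1/\sigma)\,d\sigma=0,\qquad j\geq0 .
\]
An integrable, exponentially decaying function with vanishing moments is zero, so $H=0$. Hence $((e^{-tP_1}-e^{-tP_2})f,h)$ is constant in $t$, and it vanishes at $t=0$. By uniqueness for the Laplace transform, the two spectral measures associated with $f,h$ agree.
\end{proof}

\section{Wave propagation and the intertwiner}

\subsection{Unique continuation}
Call a nonnegative self-adjoint operator $P$ of second order \emph{admissible} if the eigenvalues of its principal symbol are $q_1(\xi),\dots,q_N(\xi)$ for some metrics $g_k$, and if the following holds.
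\begin{enumerate}
\item[(UC)] Let $w$ be a smooth local solution of $(\partial_t^2+P)w=0$. Wherever a smooth real function $\phi$ has a local extremum on $\supp w$, we have $(\partial_t\phi)^2=q_k(d_x\phi)$ for some $k$.
\end{enumerate}

The operators \eqref{def_P} are admissible by the case $v=0$ of the next proposition. That case is essentially in \cite{Tat,EINT}. We follow Tataru's proof, as presented in \cite{LL}, because Maxwell's equations require control of one constant. Put $\Box_k=\partial_t^2-g_k^{ab}(x)\partial_a\partial_b$. Let $L_j$ stand for any differential operator in $x$ of order at most $j$ with coefficients independent of $t$.

\begin{prop}\label{prop_uc}
Let $u=(u_k)$ and $v=(v_k)$ be smooth vector-valued functions with
\begin{equation}\label{eq_tri}
\Box_ku_k=L_1(u,v),\qquad\Box_kv_k=L_2u+L_1v .
\end{equation}
Wherever $\phi$ has a local maximum on $\supp(u,v)$, the covector $d\phi$ is characteristic for some $\Box_k$.
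\end{prop}

\begin{proof}
Suppose this fails at $z=(t,x)=0$, and put $\ell(z)=d\phi(0)\cdot z$. Dilate a neighborhood of size $r$ to unit size. The support then lies in $\{\ell\leq Cr|z|^2\}$, the coefficients of $L_1$ are $O(r)$, those of $L_2$ are bounded, and $\Box_k$ tends to a constant coefficient operator as $r\to0$. Set
\[
\Phi=\ell+\gamma\ell^2-|z|^2,\qquad\cT=e^{-\eps D_t^2/2\tau}e^{\tau\Phi},\qquad D=-i\partial .
\]
As $\Phi$ is quadratic, $\cT D=(D+i\tau\Phi'-\eps(\partial_t\Phi')D_t)\cT$. So for any $t$-independent operator $L$ we have $\cT L=\tilde L\cT$, with $\tilde L$ differential and of the same order in $(D,\tau)$.

Let $p$ and $\tilde p$ be the principal symbols of $\Box_k$ and $\tilde\Box_k$, and put $\Lambda^2=|\zeta|^2+\tau^2$. First take $z=0$ and $\eps=r=0$. If $\tilde p=\zeta_t=0$ and $\Lambda=1$, then $\tau$ is bounded below, because $p$ is elliptic on $\zeta_t=0$. With $p'=\partial_\zeta p(\zeta+i\tau d\ell)$, we have
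\[
\{\re\tilde p,\im\tilde p\}=2\tau\big(\gamma|\ell(p')|^2-|p'|^2\big),\qquad\im\ell(p')=2\tau p(d\ell)\neq0 .
\]
Fix $\gamma$ so that the bracket is positive at these points. By compactness,
\[
C|\tilde p|^2+C\zeta_t^2\Lambda^2+\tau\{\re\tilde p,\im\tilde p\}\geq c\Lambda^4\qquad(\tau\geq0).
\]
This persists for $|z|\leq3R$ when $R,\eps,r$ are small. Fix such $R$ and $\eps$, with $\gamma|\ell|\leq1$ for $|z|\leq R$. For $w$ supported in $|z|<3R$ and $\tau$ large, G\aa rding's inequality gives
\begin{equation}\label{eq_gard}
\|w\|_{2,\tau}\leq C_0\big(\tau^{1/2}\|\tilde\Box_kw\|+\|D_tw\|_{1,\tau}\big),\qquad\|w\|_{j,\tau}=\|(|D|^2+\tau^2)^{j/2}w\|,
\end{equation}
where $C_0$ is independent of $r$.

Take $\chi\in C_0^\infty(|z|<R)$ equal to $1$ near $0$, and $\chi_1(t)\in C_0^\infty(|t|<2R)$ equal to $1$ for $|t|\leq3R/2$. For small $r$ we have $\Phi\leq-|z|^2/2$ on $\supp\chi(u,v)$. Apply \eqref{eq_gard} to the components $w$ of $\chi_1\cT\chi(u,v)$. Commutators with $\chi$ contribute $O(e^{-c\tau})$ because $\Phi\leq-c$ there. Commutators with $\chi_1$ do the same because $e^{-\eps D_t^2/2\tau}$ has a Gaussian kernel. Splitting the frequencies at $|\zeta_t|=\tau/2C_0$ shows that $C_0\|D_tw\|_{1,\tau}\leq\frac12\|w\|_{2,\tau}+O(e^{-c\tau})$. Hence $a=\|\chi_1\cT\chi u\|_{2,\tau}$ and $b=\|\chi_1\cT\chi v\|_{2,\tau}$ satisfy
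\[
a\leq Cr\tau^{-1/2}(a+b)+O(e^{-c\tau}),\qquad b\leq C\tau^{1/2}a+Cr\tau^{-1/2}b+O(e^{-c\tau}),
\]
with $C$ independent of $r$. For $r$ small, it follows that $\|\cT\chi(u,v)\|=O(e^{-c'\tau})$ for some $c'>0$. By Tataru's lemma \cite{Tat,Hor97,LL}, a compactly supported function with this property vanishes where $\Phi>-c'$. This contradicts $0\in\supp(u,v)$.
\end{proof}

Let $d$ be the distance of a metric $g$ that dominates all $g_k$, and choose $L$ with $|\xi|_g^2\leq q_k(\xi)\leq L^2|\xi|_g^2$. Let $R_0$ be smaller than the injectivity radius of $g$.

\begin{lem}\label{lem_cones}
Let $P$ be admissible and let $w$ be a smooth solution of $(\partial_t^2+P)w=0$.
\begin{enumerate}
\item[(a)] If $w$ is defined on $\RR\times B(x,R)$, $R\leq R_0$, and has zero Cauchy data, then $w=0$ on $\{L|t|+d(\cdot,x)<R\}$.
\item[(b)] If $w$ is defined on $\RR\times M$ and $(t',x')\in\supp w$, then for every $x$ there is $(t,x)\in\supp w$ with $|t-t'|\leq d(x,x')$.
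\end{enumerate}
\end{lem}

\begin{proof}
(a) The section $1_{t>0}w$ is a smooth solution. If its support met the cone, then $Lt+(\eps^2+d(\cdot,x)^2)^{1/2}$ would attain a minimum on that support for small $\eps$, contrary to (UC). Negative times are similar.

(b) By subdividing a geodesic we may assume $d(x,x')<R_0$. For small $\eps$, (UC) shows that the minimum of $(\eps^2+(t-t')^2)^{1/2}+d(\cdot,x)$ on $\supp w$ is attained on $\RR\times\{x\}$. This minimum is at most $\eps+d(x,x')$. Let $\eps\to0$.
\end{proof}

\subsection{The intertwiner and its support}
From here through Lemma \ref{lem_moment}, $P_1$ and $P_2$ are any admissible operators, with the same $N$, that agree on $U$ and satisfy \eqref{eq_cos} for $|t|<2T$, with $T$ as in Theorem \ref{thm_main}(b). We write $q_k^{(i)}$ for the forms of $P_i$, and use the same $d,L,R_0$ for both manifolds. The first step is a form of the continuation of data in time; compare \cite{BL}.

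\begin{prop}\label{prop_U}
There is a unitary operator $\cU:L^2(M_1;E_1)\to L^2(M_2;E_2)$ with $\cU P_1=P_2\cU$ and $\cU f=f$ for $f\in L^2(U;E)$.
\end{prop}

\begin{proof}
We claim that the sections $\cC_i(t)f$, with $|t|<T$ and $f\in C_0^\infty(U;E)$, span a dense subspace. If $u$ is orthogonal to them, then $\cC_i(t)u=0$ on $(-T,T)\times U$. Mollifying in $t$ produces smooth solutions, and Lemma \ref{lem_cones}(b) shows that these vanish at $t=0$. So $u=0$. The same holds for $T-\eps$ in place of $T$ if $\eps$ is small.

Since $2\cC_i(t)\cC_i(t')=\cC_i(t+t')+\cC_i(t-t')$, equation \eqref{eq_cos} shows that $\cC_1(t)f\mapsto\cC_2(t)f$ extends to a unitary operator $\cU$. The same identity gives $\cU\cC_1(t')=\cC_2(t')\cU$ for $|t'|<\eps$. Taking the second derivative at $t'=0$ gives $\cU P_1=P_2\cU$.
\end{proof}

By ellipticity, $\cU$ and $\cU^*$ preserve smoothness. Let $S\subset M_2\times M_1$ be the support of the Schwartz kernel of $\cU$. Let $Z\subset\RR\times M_2\times M_1$ be the support of the kernel of $\cC_2(t)\cU=\cU\cC_1(t)$. Put $w_f(t)=\cC_2(t)\cU f$. Then $(t,x,y)\in Z$ if and only if there are smooth $f_j$ with supports shrinking to $y$ and points of $\supp w_{f_j}$ converging to $(t,x)$. Passing to $\cU^*$ exchanges the roles of $x$ and $y$.

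Define the arrival time
\[
\Theta(x,y)=\min\{|t|:(t,x,y)\in Z\},
\]
and write $S_y=\{x:(x,y)\in S\}$ and $S^x=\{y:(x,y)\in S\}$. Lemma \ref{lem_cones}(b), applied to the $w_{f_j}$, shows that $\Theta$ is $1$-Lipschitz in each variable. If $d(x,S_y)>R$, then $\cU f=0$ on $B(x,R)$ for all $f$ supported near $y$. So Lemma \ref{lem_cones}(a) gives
\begin{equation}\label{eq_theta}
L\Theta(x,y)\geq\min\{R_0,d(x,S_y)\},\qquad L\Theta(x,y)\geq\min\{R_0,d(y,S^x)\}.
\end{equation}
In particular $S=\{\Theta=0\}$.

The kernel of $\cU$ solves an ultrahyperbolic system in $(x,y)$. For analytic coefficients the next statement would be Holmgren's theorem \cite[Sections 8.5--8.6]{Hor83} for that system. It is the basic tool of this paper.

\begin{prop}\label{prop_holm}
If a smooth real function $\phi$ has a local maximum on $S$ at $z_0$, then
\begin{equation}\label{eq_holm}
q_k^{(2)}(d_x\phi)=q_l^{(1)}(d_y\phi)\quad\text{at $z_0$, for some $k$ and $l$.}
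\end{equation}
\end{prop}

\begin{proof}
We first claim that if $\Phi$ has a local maximum on $Z$ at $(t_0,x_0,y_0)$, then at that point
\begin{equation}\label{eq_Z}
q_k^{(2)}(d_x\Phi)=(\partial_t\Phi)^2=q_l^{(1)}(d_y\Phi)\quad\text{for some $k$ and $l$.}
\end{equation}
We may assume that the maximum is strict. Choose $f_j$ for this point as above, and maximize $\Phi(\cdot,\cdot,y_0)$ over the part of $\supp w_{f_j}$ in a small closed ball about $(t_0,x_0)$. Any cluster point $p$ of the maximizers satisfies $(p,y_0)\in Z$ and $\Phi(p,y_0)\geq\Phi(t_0,x_0,y_0)$. So the maximizers converge to $(t_0,x_0)$, and (UC) gives the first equality in the limit. The second follows by symmetry.

Now let $\phi(z_0)=0$ and $d\phi(z_0)\neq0$, and work in coordinates. By \eqref{eq_theta}, $\Theta\geq c\,d(\cdot,S)\geq c'\phi$ near $z_0$. Since $\Theta$ is also Lipschitz,
\[
\kappa=\liminf_{z\to z_0,\ \phi(z)>0}\frac{\Theta(z)}{\phi(z)}\in(0,\infty).
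\]
Choose $z_j\to z_0$ realizing this limit, and put $r_j=\phi(z_j)$. For a small fixed $a>0$ we have $r_j/2\leq\phi\leq2r_j$ on $B_j=\{|z-z_j|\leq ar_j\}$. There are positive $\eps_j\to0$ such that $\Theta-\kappa\phi\geq-\eps_jr_j$ on $B_j$ and $\Theta-\kappa\phi\leq\eps_jr_j$ at $z_j$. Therefore, for large $j$,
\[
\Theta(z)-\kappa\phi(z)+\sqrt{\eps_j}\,|z-z_j|^2/r_j
\]
attains its minimum over $B_j$ at an interior point $z_j'$. As $\Theta(z_j')>0$, the function
\[
\Phi(t,z)=-t+\kappa\phi(z)-\sqrt{\eps_j}\,|z-z_j|^2/r_j
\]
has a local maximum on $Z$ at $(\Theta(z_j'),z_j')$. There $d_z\Phi\to\kappa\,d\phi(z_0)$. So \eqref{eq_Z} gives $\kappa^2q_k^{(2)}(d_x\phi)=1=\kappa^2q_l^{(1)}(d_y\phi)$ at $z_0$, for some $k$ and $l$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}

\subsection{Regular points and adapted coordinates}
Call $y\in M_1$ \emph{regular} if, on sections supported near $y$, the operator $\cU$ is the pushforward by a smooth bundle isomorphism $\Psi$ covering a local diffeomorphism $\psi$. The set $G$ of regular points is open and contains $U$. Our aim is to show that $G=M_1$.

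By unitarity, $S_y=\{\psi(y)\}$ and $S^{\psi(y)}=\{y\}$ for $y\in G$. So $\psi$ and $\Psi$ are defined on all of $G$, and $\psi$ is injective. Since $\Psi$ conjugates the principal symbols, $d\psi$ and its inverse are bounded. By unitarity, so are $\Psi$ and its inverse.

Let $\bar y\in G$ and $(x,y)\in S$. Then $\Theta(x,\bar y)\leq d(y,\bar y)$, and likewise in the other variable. By \eqref{eq_theta},
\begin{equation}\label{eq_cone}
d(x,\psi(\bar y))\leq L\,d(y,\bar y),\qquad d(y,\bar y)\leq L\,d(x,\psi(\bar y)),
\end{equation}
each inequality holding when its right side is less than $R_0$. Hence $\psi$ extends continuously to $\overline G$, and \eqref{eq_cone} holds for $\bar y\in\overline G$.

Fix $y_0\in\overline G$ and put $x_0=\psi(y_0)$. Coordinates centered at $y_0$ and $x_0$, together with frames of $E_1$ and $E_2$, are called \emph{adapted} if in them $\psi$ and $\Psi$ are the identity on $G$.

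\begin{lem}\label{lem_chart}
Any coordinates and frame at $y_0$ are part of an adapted system. Every interior point of $\overline G$ is regular.
\end{lem}

\begin{proof}
Let $y^a$ be the coordinates and $e_\alpha$ the frame, cut off away from $y_0$. The sections $\cU e_\alpha$ are smooth and equal $\Psi e_\alpha$ over $\psi(G)$. As $\Psi^{-1}$ is bounded, they form a frame near $x_0$. Let $x^a$ be the real part of the first component of $\cU(y^ae_1)$ in this frame. It is smooth and equals $y^a\circ\psi^{-1}$ on $\psi(G)$. As $d\psi$ is bounded, the $x^a$ are coordinates near $x_0$.

If $y_0$ is interior to $\overline G$, then \eqref{eq_cone} shows that $S$ lies in the diagonal near $(0,0)$. There $\cU$ does not increase supports, so it is a differential operator by Peetre's theorem. Being bounded on $L^2$, it has order zero, and in our frames it is the identity.
\end{proof}

Until the end of Section \ref{sec_super}, we assume that $G$ contains an open ball with $y_0$ on its boundary, and that the metrics of $P_1$ are pairwise distinct at $y_0$. We use adapted coordinates in which this ball is $\{y^n<0\}$ near $0$, and write $\nu=dy^n$. After renumbering the metrics of $P_2$, we have $q^{(2)}_k=q^{(1)}_k$ for $x^n\leq0$ near $0$. By \eqref{eq_cone},
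\begin{equation}\label{eq_cone2}
|x-y|\leq C\min(x^n_+,y^n_+)\qquad\text{for $(x,y)\in S$ near $(0,0)$.}
\end{equation}

\subsection{The support is tangent to the diagonal}
In this subsection $q_k$ and $\langle\cdot,\cdot\rangle_k$ are evaluated at the origin. Put $\bar q_k(\omega)=\min_{a\in\RR}q_k(\omega+a\nu)$, and consider the following condition.
\begin{enumerate}
\item[(T)] There is a covector $\omega_0$ with $\langle\omega_0,\nu\rangle_k=0$ for $k<N$, such that the numbers $q_k(\omega_0)$ are pairwise distinct and so are the numbers $\bar q_k(\omega_0)$.
\end{enumerate}

\begin{lem}\label{lem_T}
If $N\geq2$, then (S1) at $y_0$ implies (T).
\end{lem}

\begin{proof}
By simultaneous diagonalization, the difference of two inner products is definite on some $j$-dimensional subspace if and only if the same is true of their duals. The space $W=\{\omega:\langle\omega,\nu\rangle_k=0\text{ for }k<N\}$ has dimension at least $n-N+1$. So $q_k-q_l$ does not vanish identically on $W$.

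Next, $\bar q_k$ is dual to the restriction of $g_k$ to $\ker\nu$, and $g_k-g_l$ is definite on an $(N-1)$-dimensional subspace of $\ker\nu$. Since $W$ injects into the $(n-1)$-dimensional space $(\ker\nu)^*$, the form $\bar q_k-\bar q_l$ does not vanish identically on $W$ either. A generic $\omega_0\in W$ satisfies (T).
\end{proof}

\begin{prop}\label{prop_thin}
If (T) or (S2) holds at $y_0$, then $|x-y|=o(|y|)$ as $(x,y)\to(0,0)$ in $S$.
\end{prop}

\begin{proof}
Let $\Sigma\subset\RR^{2n}$ be the set of all limits of sequences $(z_j-(p_j,p_j))/r_j$, where $z_j\in S$, $r_j\downarrow0$, $p_j\to0$ and $p_j^n=0$. This set is closed and satisfies \eqref{eq_cone2}. It is invariant under dilations and under translation by $(p,p)$ with $p^n=0$. It also inherits property \eqref{eq_holm}, with the constant forms $q_k$. Indeed, a strict local maximum of $\phi$ on $\Sigma$ is a limit of local maxima on suitable sets $(S-(p_j,p_j))/r_j$.

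It suffices to show that $\Sigma$ lies in the diagonal. Equivalently, we show that the compact set
\[
K=\{0\}\cup\{x-e_n:(x,e_n)\in\Sigma\}
\]
equals $\{0\}$. Put $F(\omega)=\max_{z\in K}\omega\cdot z\geq0$ and $\omega'=\omega+F(\omega)\nu$. If $F(\omega)>0$, then $\omega\cdot(x-y)-F(\omega)y^n$ attains its maximum $0$ on $\Sigma\cap\{y^n>0\}$. So for every $\omega$ there are $k,l$ with $q_k(\omega)=q_l(\omega')$.

We refine this relation. The function $f(a)=a+F(\omega+a\nu)$ is convex, with slopes of the form $1+z^n$, $z\in K$. By \eqref{eq_cone2} these lie in a compact subset of $(0,\infty)$, so $f$ is an increasing bijection of $\RR$. For some pair $k,l$, the identity $q_k(\omega+a\nu)=q_l(\omega+f(a)\nu)$ holds along a sequence $a\downarrow0$. Comparing values and right derivatives at $0$ gives
\begin{equation}\label{eq_star}
q_k(\omega)=q_l(\omega'),\qquad\sgn\langle\omega,\nu\rangle_k=\sgn\langle\omega',\nu\rangle_l .
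\end{equation}
A parabola is injective on each side of its vertex. Hence $k\neq l$ in \eqref{eq_star} whenever $F(\omega)>0$. In particular, if $F(\omega)=0$ and the numbers $q_k(\omega)$ are distinct, then $F$ vanishes near $\omega$.

Assume (S2), with norm $|\cdot|_*$. The zero set of $F$ is then open and closed in the connected set $\RR^n\setminus\{0\}$. Take $\omega_0\neq0$ orthogonal to $\nu$ for this norm, form $f$ with $\omega_0$, and choose $a$ with $a+f(a)=0$. For $\omega=\omega_0+a\nu$ we have $|\omega|_*=|\omega'|_*$, so \eqref{eq_star} forces $k=l$ and $F(\omega)=0$. Thus $F\equiv0$ and $K=\{0\}$.

Assume (T), and suppose that $F(\omega_0)>0$. For $\omega$ on the line $\omega_0+\RR\nu$ and $k\neq l$, the signs in \eqref{eq_star} are not zero, since otherwise $\bar q_k(\omega_0)=\bar q_l(\omega_0)$. There are two cases.
\begin{itemize}
\item If $\langle\omega_0,\nu\rangle_N\leq0$, take $\omega=\omega_0$. Then $k=N$ and $l<N$.
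\item If $\langle\omega_0,\nu\rangle_N>0$, take $\omega=\omega_0+a\nu$ with $\omega'=\omega_0$, so that $a<0$. Then $l=N$ and $k<N$.
\end{itemize}
In both cases the left sign in \eqref{eq_star} is negative and the right sign is positive, a contradiction. So $F(\omega_0)=0$, and likewise $F(-\omega_0)=0$. Then $F$ vanishes near $\pm\omega_0$. Hence $K$ is annihilated by an open set of covectors, and $K=\{0\}$.
\end{proof}

\subsection{The metrics control the support}
Assume from now on that (T) or (S2) holds. We dilate both coordinate systems so that a neighborhood of size $r$ has unit size, and multiply $P_i$ by $r^2$, keeping the same notation. All constants below are independent of the small parameter $r$ and of $t\in[\frac12,1]$. Write $x=(x',x^n)$ and set
\[
\rho(x)=x^n+\alpha|x'|^2,\qquad D_t=\{x:x^n\geq-1,\ \rho(x)\leq t\}.
\]
On $D_1$ we have $|d\rho-\nu|\leq\sqrt{8\alpha}$. So we may fix a small $\alpha>0$ and a basis of unit covectors $\omega_1,\dots,\omega_n$ close to $\nu$ such that, on $D_1$ and for both systems,
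\begin{equation}\label{eq_dirs}
\langle\omega_j,d\rho\rangle_k\geq c,\qquad|q_k(\omega_j)-q_l(\omega_j)|\geq c\quad(k\neq l).
\end{equation}
Define
\[
\delta(t)=\max\{|x-y|:(x,y)\in S,\ x\in D_t\},\qquad\mu(t)=\max_k\max_{D_t}|q_k^{(2)}-q_k^{(1)}| .
\]
By Proposition \ref{prop_thin}, $\delta(1)\to0$ as $r\to0$. Since the metrics are smooth and agree on a half-space, $\mu(1)=O(r^\infty)$.

\begin{prop}\label{prop_linear}
There are $c_1,C_1>0$ such that $\delta(t-h)\leq C_1\mu(t)$ whenever $\frac12\leq t-h<t\leq1$ and $\delta(t)\leq c_1h$.
\end{prop}

\begin{proof}
Use the norm $\|z\|=\max_j|\omega_j\cdot z|\leq|z|$. Take a smooth function $\beta$ with $\beta=0$ on $(-\infty,t-h]$, $\beta(t)=\delta(t)$ and $0\leq\beta'\leq2c_1$. Let
\[
\sigma=\max\{e^{-\rho(x)}\|x-y\|-\beta(\rho(x)):(x,y)\in S,\ x\in D_t\}.
\]
It suffices to prove $\sigma\leq C\mu(t)$, so suppose $\sigma>0$. At a maximum point $x\neq y$, hence $x^n\geq0$. Also $\rho(x)<t$ because $\beta(t)=\delta(t)$. So $x$ is interior to $D_t$.

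Put $b(\rho)=e^\rho(\sigma+\beta(\rho))$. For some $\omega=\pm\omega_j$, the function $\omega\cdot(x-y)-b(\rho(x))$ has a local maximum on $S$ at this point. There
\[
\sigma\leq b=\|x-y\|\leq b'\leq Cc_1 .
\]
Proposition \ref{prop_holm} gives $q_k^{(2)}(x,\omega-b'd\rho)=q_l^{(1)}(y,\omega)$. If $c_1$ and $r$ are small, \eqref{eq_dirs} forces $k=l$. The dilated metrics have derivatives of size $O(r)$, so
\[
2b'\,|\langle\omega,d\rho\rangle_k|\leq C\big(b'^2+rb+\mu(t)\big).
\]
By \eqref{eq_dirs}, the first two terms on the right can be absorbed. Thus $\sigma\leq b'\leq C\mu(t)$.
\end{proof}

\subsection{The support controls the metrics}\label{sec_super}
Fix $t$ with $\delta=\delta(t)>0$. We write $f=\cO(\delta^a)$ if $\|f\|_{C^j(D_t)}\leq C_{j,a'}\delta^{a'}$ for every $j$ and every $a'<a$. For a differential operator this refers to its coefficients. The interpolation inequalities hold uniformly on the convex bodies $D_t$. So $f=\cO(\delta^a)$ as soon as all derivatives of $f$ are uniformly bounded and $\|f\|_{L^2(D_t)}\leq C_{a'}\delta^{a'}$ for all $a'<a$.

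By Proposition \ref{prop_thin}, on any fixed ball $\cU$ spreads supports by a distance that tends to zero with $r$. It therefore acts, through a cutoff, on sections defined on a fixed neighborhood of $D_1$, and still intertwines $P_1$ and $P_2$. It is bounded on $L^2$ uniformly in $r$, because both spaces were dilated by the same factor. By $P_2^j\cU=\cU P_1^j$ and interior elliptic estimates, it maps bounded sets of $C^\infty$ to bounded sets of $C^\infty(D_1)$, again uniformly in $r$.

Let $I$ be the identity matrix. Define smooth matrix functions $U_0,V^a$ and an operator $\mathcal R$ by
\[
U_0=\cU I,\qquad V^a=\cU(y^aI)-x^aU_0,\qquad\cU=U_0+V^a\partial_a+\mathcal R .
\]
For $x^n\leq0$ we have $U_0=I$ and $V^a=0$.

\begin{lem}\label{lem_moment}
We have $V^a=\cO(\delta)$ and
\begin{equation}\label{eq_approx}
P_2(U_0+V^a\partial_a)-(U_0+V^a\partial_a)P_1=\cO(\delta^2).
\end{equation}
\end{lem}

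\begin{proof}
Cover $D_t$ by $O(\delta^{-n})$ cubes $\Omega$ of side $\delta$. Let $\Omega^*$ be the cube with the same center $p$ and side $4\delta$. On $\Omega\cap D_t$ the section $\cU u$ depends only on $u|_{\Omega^*}$. The $L^2$ bound thus gives
\[
\|\cU u\|_{L^2(\Omega\cap D_t)}\leq C\delta^{n/2}\sup_{\Omega^*}|u| .
\]
Since $V^a=\cU((y^a-p^a)I)-(x^a-p^a)U_0$, we get $\|V^a\|_{L^2(\Omega\cap D_t)}\leq C\delta^{1+n/2}$. The operator $\mathcal R$ annihilates affine functions. Subtracting from $u$ its first order Taylor polynomial at $p$, we get $\|\mathcal Ru\|_{L^2(\Omega\cap D_t)}\leq C\delta^{2+n/2}\|u\|_{C^2}$.

Summing over the cubes and interpolating shows that $V^a=\cO(\delta)$, and that $\mathcal Ru=\cO(\delta^2)$ for $u$ in a bounded set of $C^\infty$. The left side of \eqref{eq_approx} equals $\mathcal RP_1-P_2\mathcal R$. It is a differential operator of order three, so its coefficients can be read off from its action on polynomials of degree at most three.
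\end{proof}

We now return to the operators \eqref{def_P}. Near $y_0$, the map $\Psi$ sends $E_1^k$ to $E_2^k$, since these are the eigenspaces of the principal symbols at a generic covector. Take a frame $e_\alpha$ of each $E_1^k$, and frame $E_2^k$ by the $E_2^k$-components of the $\cU e_\alpha$. Then replace $x^a$ by $x^a+\re\tr V^a_{11}/\rk E^1$. We make these choices before dilating. They change nothing over $\psi(G)$, so the system remains adapted, and now
\begin{equation}\label{eq_norm}
(U_0)_{kk}=I,\qquad\re\tr V^a_{11}=0 .
\end{equation}

\begin{prop}\label{prop_super}
If $P_1$ is interacting and separated at $y_0$, there are $C_2,\theta>0$ such that
\begin{equation}\label{eq_super}
\mu(t)\leq C_2\,r^{-C_2}\,\delta(t)^{1+\theta}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem_moment}, $P_2U_0-U_0P_1=\cO(\delta)$. Its principal part gives $(q_k^{(2)}-q_l^{(1)})(U_0)_{kl}=\cO(\delta)$. The metrics are distinct, so $W=U_0-I=\cO(\delta)$, and then $P_2-P_1=\cO(\delta)$. Thus \eqref{eq_approx} becomes
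\begin{equation}\label{eq_lin}
P_2-P_1+[P_1,W+V^a\partial_a]=\cO(\delta^2).
\end{equation}
Write $q_k=q_k^{(1)}$ and
\[
-P_1=\diag\big(q_k(x,\partial)\big)+B^a\partial_a+\Gamma,\qquad B(\xi)=B^a\xi_a,\qquad V(\xi)=V^a\xi_a .
\]
The third order part of \eqref{eq_lin} is $(q_k-q_l)(\xi)V_{kl}(\xi)=\cO(\delta^2)$. Multiplication by a nonzero polynomial is injective, so $V_{kl}=\cO(\delta^2)$ for $k\neq l$. We discard these blocks from \eqref{eq_lin}. Split
\[
V_{kk}=v_kI+Y_k,\qquad v_k=\re\tr V_{kk}/\rk E^k .
\]
Each $v_k$ is a real vector field, and $v_1=0$ by \eqref{eq_norm}.

\emph{Diagonal blocks.} The second order part of the $(k,k)$ block of \eqref{eq_lin} is
\begin{equation}\label{eq_diag}
(q_k^{(2)}-q_k)I+\partial_{\xi_a}q_k\,\partial_{x^a}V_{kk}(\xi)-V_{kk}^a\,\partial_{x^a}q_k+[B_{kk}(\xi),V_{kk}(\xi)]=\cO(\delta^2).
\end{equation}
The real part of its normalized trace gives
\begin{equation}\label{eq_lie}
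q_k^{(2)}-q_k=v_k^a\,\partial_{x^a}q_k-\partial_{\xi_a}q_k\,\partial_{x^a}v_k(\xi)+\cO(\delta^2).
\end{equation}
Subtract this from \eqref{eq_diag} and put $\xi=\omega_j$. Since $\partial_xq_k$ and $B$ are $O(r)$, we obtain, for any $a<2$,
\[
|X_j(Y_k(\omega_j))|\leq Cr|Y_k|+C_a\delta^a,\qquad X_j=\partial_\xi q_k(x,\omega_j)\cdot\partial_x .
\]
By \eqref{eq_dirs}, $X_j\rho\geq2c$. So the backward integral curve of $X_j$ from a point of $D_t\cap\{x^n>0\}$ stays in $D_t$ until it reaches $\{x^n=0\}$, which takes a bounded time. There $Y_k=0$. Integrating, we find $\sup_{D_t}|Y_k|\leq Cr\sup_{D_t}|Y_k|+C_a\delta^a$. Hence $Y_k=\cO(\delta^2)$ for small $r$, and we discard it as well.

\emph{Off-diagonal blocks.} Let $k\neq l$ and $w=v_l-v_k$. The second order part of the $(k,l)$ block of \eqref{eq_lin} is
\begin{equation}\label{eq_off}
(q_k-q_l)(\xi)\,W_{kl}+w(\xi)\,B_{kl}(\xi)=\cO(\delta^2).
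\end{equation}
By separation, $q_k-q_l$ is definite on a $2$-plane. So every hyperplane contains a unit covector at which $|q_k-q_l|\geq c$. Choosing such a covector with $w(\xi)=0$ at each point shows that $W_{kl}=\cO(\delta^2)$. Then \eqref{eq_off} gives $w(\xi)B_{kl}(\xi)=\cO(\delta^2)$. If $m=0$, the first order parts of $P_1$ and $P_2$ are block diagonal. After $W$ is discarded, the first order part of the $(k,l)$ block of \eqref{eq_lin} is then $w(\xi)\Gamma_{kl}=\cO(\delta^2)$.

Suppose that $k$ and $l$ are joined in the graph at $y_0$. For either value of $m$ we have found that
\[
|b(rx)|\,|w(x)|\leq Cr^{-2}\delta^{3/2}\quad\text{on }D_t,
\]
where $b$ is a real component of the undilated order $m$ symbol of $A_{kl}$. We choose $b$ so that $\partial_e^Jb(0)\neq0$ for some vector $e$ and some $J\geq0$.

Let $x\in D_t$ and $0<h\leq1$. By convexity, $D_t$ contains a ball of radius $ch$ within distance $Ch$ of $x$. Taking a $J$-th finite difference along $e$, we find a point $\tilde x$ in this ball with $|b(r\tilde x)|\geq c(rh)^J$. Since $w=\cO(\delta)$, for any $a<1$ we get
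\[
|w(x)|\leq Cr^{-2-J}h^{-J}\delta^{3/2}+C_ah\delta^a .
\]
Take $h=\delta^{1/(2J+2)}$ and $a$ close to $1$, and interpolate. This gives $\|w\|_{C^1(D_t)}\leq Cr^{-2-J}\delta^{1+\theta}$ for some $\theta>0$. The graph is connected and $v_1=0$, so every $v_k$ obeys a bound of this form. Now \eqref{eq_super} follows from \eqref{eq_lie}.
\end{proof}

\begin{prop}\label{prop_reg}
If (T) or (S2) holds at $y_0$, and \eqref{eq_super} holds, then $y_0$ is regular.
\end{prop}

\begin{proof}
Proposition \ref{prop_linear} with $t=1$ and $h=\frac14$ gives $\delta(\frac34)=O(r^\infty)$. Fix $r$ so small that
\[
C_1C_2\,r^{-C_2}\,\delta(\tfrac34)^\theta\leq\tfrac12,\qquad\delta(\tfrac34)\leq c_1/8 .
\]
Put $t_0=\frac34$, and $t_{j+1}=t_j-\delta(t_j)/c_1$ as long as $\delta(t_j)>0$. Proposition \ref{prop_linear} and \eqref{eq_super} show inductively that $t_{j+1}\geq\frac12$ and $\delta(t_{j+1})\leq\frac12\delta(t_j)$. Hence $\delta(\frac12)=0$. As $D_{1/2}$ is a neighborhood of $0$, the set $S$ lies in the diagonal near $(0,0)$. We conclude as in Lemma \ref{lem_chart}.
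\end{proof}

\subsection{Recovery of the manifold, bundle and operator}
Let $M'\subset M_1$ be the dense, connected, open set in Theorem \ref{thm_main}. It meets $U\subset G$. Suppose $M'\not\subset G$. Take a point of $G$ close to $M'\cap\partial G$, and let $y_0$ be a nearest point to it outside $G$. Then $y_0\in M'$ lies on the boundary of a small ball contained in $G$. By Lemma \ref{lem_T} and Propositions \ref{prop_super} and \ref{prop_reg}, $y_0$ is regular, a contradiction. So $G$ is dense, and $G=M_1$ by Lemma \ref{lem_chart}.

Now $\psi$ is an injective local diffeomorphism between closed, connected manifolds, hence a diffeomorphism, and $\Psi$ conjugates $P_1$ to $P_2$. Over $M'$ the map $\Psi$ sends each $E_1^k$ onto some $E_2^l$. By continuity and connectedness this holds everywhere with $l$ constant, and $l=k$ because $\Psi$ is the identity over $U$. The principal symbols show that $\psi$ is an isometry for each $g_k$. Since $\cU$ is unitary, $\Psi$ is then unitary on each fibre. Finally, the diagonal blocks of $P$ determine the connections through
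\[
P_{kk}(fu)-fP_{kk}u=-2\nabla^k_{\operatorname{grad}_{g_k}f}u+(\Delta_{g_k}f)u,
\]
where $\Delta_{g_k}\geq0$. So $\Psi$ preserves each $\nabla^k$, and therefore also $A$. This proves Theorem \ref{thm_main}. \qed

\section{Proof of Theorem \ref{thm_max}}

\subsection{Reduction to an admissible operator}
Let $P^{\rm M}={*_\epsilon}d{*_\mu}d$, a nonnegative self-adjoint operator on $1$-forms with the $L^2$ product of $g_\epsilon$. The current $\mathsf J=\chi(t){*_\epsilon}f$ produces the field
\[
\mathsf E(t)=-\int_0^t\chi(\sigma)\cos\big((t-\sigma)\sqrt{P^{\rm M}}\big)f\,d\sigma .
\]
So the two operators $P_i^{\rm M}$ have the same spectral measures on $C_0^\infty(U;\Lambda^1)$. Since $H^1(M;\RR)=0$, the spectral projection at $0$ is $d\Delta^{-1}d^*$, where $\Delta=d^*d$ is the scalar Laplacian of $g_\epsilon$.

Every $\varphi\in C_0^\infty(U)$ of mean zero is $d^*f$ for some $f\in C_0^\infty(U;\Lambda^1)$. Hence the solutions of $\Delta_iu_i=\varphi$ agree on $U$ up to a constant. Take a ball $B\Subset U$. Any smooth harmonic function on $M\setminus B$ extends to a solution of such an equation. So the two metrics $g_\epsilon$ on $M\setminus B$ have the same Dirichlet-to-Neumann map.

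By \cite{OAIa}, two smooth metrics on a compact, connected manifold of dimension at least three that have the same Dirichlet-to-Neumann map differ by a diffeomorphism fixing the boundary. In boundary normal coordinates this isometry is the identity near $\partial B$. It therefore extends by the identity over $B$, and it is then the identity on the connected set $U$. After pulling back, we may assume that the two media have the same $g_\epsilon$. It remains to show that they have the same $g_\mu$.

Use $g_\epsilon$ for vector notation, with $\curl={*_\epsilon}d$. For a uniaxial medium,
\[
P^{\rm M}=\curl\beta\curl,\qquad\beta={*_\mu}{*_\epsilon}=bI+(b'-b)\,e\otimes e,
\]
where $b\neq b'$ are positive functions and $e$ is a unit vector field, defined up to sign. Fix a constant $c$ larger than $b$ and $b'$ for both media, and put $P=P^{\rm M}+c\,dd^*$. Then
\[
\cos(t\sqrt P)=\cos(t\sqrt{P^{\rm M}})+\cos(t\sqrt{c\,dd^*})-I,
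\]
so $P_1$ and $P_2$ satisfy \eqref{eq_cos} for all $t$. The principal symbol of $P$ is
\[
Q(\xi)=b|\xi|^2I+(c-b)\,\xi\otimes\xi+(b'-b)(\xi\times e)\otimes(\xi\times e).
\]
Its eigenvalues are
\[
q_1=c|\xi|^2,\qquad q_2=b|\xi|^2,\qquad q_3=b|\xi|^2+(b'-b)|\xi\times e|^2,
\]
with eigenvectors $\xi$, $\xi\times(\xi\times e)$ and $\xi\times e$.

Let $(\partial_t^2+P)u=0$, and put $\sigma=d^*u$ and $h=e\cdot\curl u$. Then $Pu=\curl(b\curl u+(b'-b)he)+c\,d\sigma$. Also $d^*Pu=c\Delta\sigma$ and $(\xi\times e)^TQ=q_3(\xi\times e)^T$. These three identities give
\[
\Box_2u=L_1(u,\sigma,h),\qquad\Box_1\sigma=L_1\sigma,\qquad\Box_3h=L_2u .
\]
This system has the form \eqref{eq_tri}, so $P$ is admissible. Let $\cU$ be given by Proposition \ref{prop_U}. By construction it maps real forms to real forms.

\subsection{Recovery of the permeability}
Let $y_0$ lie on the boundary of a ball contained in $G$. We check the two hypotheses of Proposition \ref{prop_reg}.

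The plane $\nu^\perp$ is orthogonal to $\nu$ for both $q_1$ and $q_2$, and each difference $q_k-q_l$ is definite on some $2$-plane. As in Lemma \ref{lem_T}, neither $q_k-q_l$ nor $\bar q_k-\bar q_l$ vanishes identically on $\nu^\perp$. So (T) holds.

For \eqref{eq_super}, use real frames $e_\alpha$ and $\cU e_\alpha$, and correct the coordinates as before, so that $U_0=I$ and $\tr V^a=0$. Lemma \ref{lem_moment} gives $P_2-P_1=\cO(\delta)$, and then
\begin{equation}\label{eq_linmax}
P_2-P_1+[P_1,V^a\partial_a]=\cO(\delta^2).
\end{equation}
In particular $[Q(\xi),V(\xi)]=\cO(\delta^2)$.

We claim that a matrix $V(\xi)$ which is linear in $\xi$ and commutes with $Q(\xi)$ is scalar. Take $e=e_3$. For generic $\xi$ the eigenvalues of $Q$ are simple, so
\[
V(\xi)=h_2I+(h_1-h_2)\frac{\xi\otimes\xi}{|\xi|^2}+(h_3-h_2)\frac{(\xi\times e)\otimes(\xi\times e)}{\xi_1^2+\xi_2^2}.
\]
The vectors $h_1\xi=V\xi$ and $h_3\,\xi\times e=V(\xi\times e)$ are polynomial, so $h_1$ and $h_3$ are linear. So is $h_2=\tr V-h_1-h_3$. The $(3,3)$ entry of $V$ is polynomial only if $h_1=h_2$. The $(1,1)$ entry is then polynomial only if $h_3=h_2$. This proves the claim.

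Thus the linear map $V\mapsto([Q,V],\tr V)$ is injective at the origin, and it is bounded below on $D_1$ for small $r$. Hence $V=\cO(\delta^2)$, and \eqref{eq_linmax} gives $P_2-P_1=\cO(\delta^2)$. Comparing eigenvalues on an open set of covectors where they are simple, we obtain $\mu(t)\leq C\delta(t)^{3/2}$.

So $y_0$ is regular. It follows that $G=M$, and $\cU$ is the pushforward by a bundle isomorphism. Let $\varphi$ be an eigenfunction of $\Delta$. Then $d\varphi$ and $\cU d\varphi$ are eigenforms of $P_2$ with the same eigenvalue, and they agree on $U$. By Lemma \ref{lem_cones}(b), they are equal. So $\cU$ fixes every exact form, and a bundle isomorphism with this property is the identity. Therefore $P_1=P_2$. The principal symbols now give $\beta_1=\beta_2$, and so the metrics $g_\mu$ agree. \qed

\end{document}
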